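\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title[The K-theoretic mirror map and canonical models]{The K-theoretic mirror map and canonical models of spaces of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{N-1}$ be a very general complete intersection of multidegree $(l_1,\dots,l_c)$ with $5\sum l_j+50\le N<\sum l_j^2$. We determine the canonical model of the space of degree $d$ rational curves on $X$ for all but finitely many $d$. It is a moduli space of quasimaps, obtained from the Kontsevich space by contracting the tails of degree $k$ for exactly those $k$ in which the K-theoretic mirror map vanishes. It follows that the function field of the space of curves determines $X$, and that its higher plurigenera are twisted K-theoretic Gromov--Witten invariants of projective space. We also show that the K-theoretic Gromov--Witten invariants of $X$ with linear constraints are arithmetic genera of smooth varieties, and that the quantum K-products of linear sections have alternating signs.
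\end{abstract}
\maketitle

\section{Introduction}

The K-theoretic Gromov--Witten invariants of Givental and Lee \cite{G00,Lee} are Euler characteristics of virtual structure sheaves on spaces of stable maps. For a complete intersection $X$ in projective space, the genus zero invariants are those of the ambient space twisted by an Euler class. The permutation-equivariant mirror theorem of Givental \cite{G15} and the quantum Lefschetz theorem of Tonita \cite{To} compute them from a $q$-hypergeometric series, after a change of variables which we call the mirror map.

One motivation for this theory, recalled in \cite{To}, is to learn about the actual rational curves on $X$. When $X$ is homogeneous the moduli stacks are smooth, and the invariants are arithmetic genera of varieties of curves \cite{BM}. For a complete intersection the stacks are usually singular, and it is not clear what the invariants, or the mirror map, say about the curves.

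In this paper we answer this question for very general Fano complete intersections of large index. Our main result is that the mirror map governs the birational geometry of the space of rational curves. Suppose that it vanishes in degrees $1,\dots,\kappa$ and not in degree $\kappa+1$. Then for every $d\ge2\kappa+2$ the space of degree $d$ rational curves is of general type, and its canonical model is the moduli space of quasimaps with base points of length at most $\kappa$. If $\kappa=0$, the Kontsevich space is its own canonical model. From this we deduce a birational Torelli theorem and a formula for the plurigenera. We also prove that quantum K-products on $X$ have alternating signs. For flag varieties this is a recent theorem of Buch, Chaput, Mihalcea and Perrin \cite{BCMP}.

The closest earlier work is by Starr \cite{St}. For a general hypersurface of degree $l$ in $\PP^{N-1}$ he computed the canonical class of the Kontsevich stack and found when it is big. He proved that the stack has canonical singularities for $l+d<N$, and conjectured the same for the coarse space. Beheshti and Riedl \cite{BR} constructed pluricanonical forms when $N/2\le l\le N-4$. Glas and Hase-Liu \cite{GH} obtained terminal singularities for spaces of maps when $N$ is exponentially large in $l$, which lies outside the range of general type. Our theorem has a counterpart for pointed curves, where Hassett's spaces are log canonical models of $\overline M_{0,n}$ \cite{FS}.

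The paper is organized as follows. Section \ref{sec:K} recalls the mirror theorem, and Section \ref{sec:quasi} reviews quasimaps and their tautological classes. The main result, Theorem \ref{thm:main}, is stated in Section \ref{sec:main}. It needs control of the singularities in all degrees, which we obtain in Section \ref{sec:sing} from a lower bound for the rank of the quadratic obstructions. Section \ref{sec:proof} proves the main theorem by factoring the canonical class into two nef classes on the universal curve. Section \ref{sec:app} contains the applications and ends with an example.

\section{K-theoretic Gromov--Witten theory of complete intersections}\label{sec:K}

We work over $\CC$. Let $V$ be a vector space of dimension $N$ and $\PP=\PP(V)$. Let $X\subset\PP$ be a smooth complete intersection, defined by forms $F_1,\dots,F_c$ of degrees $l_j\ge2$. Put
\[
\ell=\sum_j l_j,\qquad \iota=N-\ell,\qquad \delta=\sum_j l_j^2-N .
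\]
We write $X_{0,n,d}$ and $\PP_{0,n,d}$ for the stacks of $n$-pointed genus zero stable maps of degree $d$, and $M_d$ for the coarse space of $X_{0,0,d}$. The cotangent line bundles are $L_i$, and $\psi_i=c_1(L_i)$. The invariants are
\[
\langle \Phi_1L^{k_1},\dots,\Phi_nL^{k_n}\rangle_{0,n,d}
=\chi\Big(X_{0,n,d},\OO^{vir}\otimes\bigotimes_i ev_i^*(\Phi_i)L_i^{k_i}\Big).
\]
Let $E=\bigoplus\OO(l_j)$ and let $E_{n,d}=\pi_*ev_{n+1}^*E$, a bundle of rank $\ell d+c$ on $\PP_{0,n,d}$. Then $X_{0,n,d}$ is the zero locus of a section of $E_{n,d}$, and $\OO^{vir}$ is the class of the Koszul complex of this section. Its push-forward is the Euler class $e_K(E_{n,d})=\sum(-1)^i\Lambda^iE_{n,d}^\vee$; see \cite{KKP} and \cite[Section 6]{To}.

Let $P=\OO(-1)$. We denote by $[\ ]_+$ the projection of rational functions of $q$ to Laurent polynomials, along the functions which are regular at $0$ and vanish at $\infty$.

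\begin{theorem}[\cite{G15}, {\cite[Section 6]{To}}]
The series
\[
\mathcal I=\sum_{k\ge0}Q^k\mathcal I_k,\qquad
\mathcal I_k=(1-q)\frac{\prod_j\prod_{r=1}^{l_jk}(1-P^{l_j}q^r)}{\prod_{r=1}^k(1-Pq^r)^N},
\]
is the value of the permutation-equivariant $J$-function of $X$ at the input $\mathbf t=\sum_{k\ge1}Q^k\mathbf t_k$, where $\mathbf t_k=[\mathcal I_k]_+$.
\end{theorem}

We call $\mathbf t$ the \emph{mirror map}. Consider the integer-valued polynomial
\begin{equation}\label{eq:p}
p(k)=\tfrac12(\delta k^2-\iota k+4).
\end{equation}
The function $\mathcal I_k$ is regular at $q=0$, and its expansion at $q=\infty$ begins with a unit times $q^{p(k)-1}$. Therefore
\begin{equation}\label{eq:t}
\mathbf t_k=0\quad\Longleftrightarrow\quad p(k)\le0 .
\end{equation}

\section{Quasimaps and tautological classes}\label{sec:quasi}

A quasimap to $\PP$ consists of a nodal curve $C$ of genus zero, a line bundle $\mathcal L$, and a section of $V\otimes\mathcal L$ which vanishes only at finitely many smooth points, the base points. Equivalently, it is a map $C\to\PP$ together with an effective divisor on the smooth locus. A \emph{tail} is one of the two subcurves into which a node divides $C$.

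Fix integers $\kappa\ge0$ and $d>2\kappa$. Let $\PP^\kappa_d$ be the stack of degree $d$ quasimaps such that
\begin{itemize}
\item every base point has length at most $\kappa$;
\item every tail has degree greater than $\kappa$;
\item every component with exactly two nodes has positive degree.
\end{itemize}
For $\kappa=0$ this is $\PP_{0,0,d}$, and for $\kappa\ge1$ it is the stack of $\epsilon$-stable quasimaps with $\epsilon=1/\kappa$. It is a proper Deligne--Mumford stack, smooth over the stack $\mathfrak M_0$ of nodal genus zero curves \cite{CKM,Tod}. There is a birational morphism
\[
\varphi:\PP_{0,0,d}\longrightarrow\PP_d^\kappa,
\]
covered by a contraction of universal curves. It replaces each maximal tail of degree $k\le\kappa$ by a base point of length $k$ \cite{Tod,CK}. The $F_j$ define a section of the bundle $\bigoplus\pi_*\mathcal L^{l_j}$. We denote its zero locus by $X^\kappa_d$, and the coarse space of this locus by $M_d^\kappa$.

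On the universal curve $\pi$ of either stack, let $H=c_1(\mathcal L)$ and let $\omega$ be the relative canonical class. Let $K$ be the canonical class of the ambient stack plus $c_1(\bigoplus\pi_*\mathcal L^{l_j})$. It restricts to the canonical class of the zero locus when the latter has the expected dimension. The following identities hold with rational coefficients; compare \cite{Pa,St,dJS}.

If $\Delta$ is the divisor of nodal curves, Grothendieck--Riemann--Roch gives $\pi_*(\omega^2)=-\Delta$, $K_{\mathfrak M_0}=-2\Delta$ and $c_1(\pi_*\mathcal L^l)=\frac12\pi_*(l^2H^2-lH\omega)$. The tangent bundle relative to $\mathfrak M_0$ is $(V\otimes\pi_*\mathcal L)/\OO$. Hence, on both stacks,
\begin{equation}\label{eq:K}
K=\tfrac12\pi_*(\delta H^2+\iota H\omega+4\omega^2).
\end{equation}

On $\PP_{0,0,d}$ put $\HH=\pi_*(H^2)$. For $k\le d/2$ let $\Delta_k$ be the divisor of curves with a tail of degree $k$. For $k<d/2$ let $T_k$ be the divisor swept out by these tails in the universal curve. Then
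\[
\pi_*(T_kH)=k\Delta_k,\qquad \pi_*(T_k\omega)=\pi_*(T_k^2)=-\Delta_k,
\]
and $\pi_*(T_jT_k)=0$ for $j\ne k$. The class $2H+d\omega-\sum(d-2k)T_k$ has degree zero on the components of the fibres, so it is pulled back from the base. Multiplying it by $H$ and by $\omega$ and pushing forward, we get
\begin{gather}
d\,\pi_*(H\omega)=-\HH+\sum k(d-k)\Delta_k,\label{eq:Hw}\\
2H+d\omega=\frac1d\,\pi^*\Big(\HH+\sum k^2\Delta_k\Big)+\sum(d-2k)T_k.\label{eq:psi}
\end{gather}

We write $K'$ for the class $K$ on $\PP^\kappa_d$. The classes $H$ and $\omega$ of that stack pull back to
\[
H'=H+\sum_{k\le\kappa}kT_k,\qquad \omega'=\omega-\sum_{k\le\kappa}T_k .
\]
Substituting in \eqref{eq:K}, we meet the polynomial \eqref{eq:p} again:
\begin{equation}\label{eq:disc}
K=\varphi^*K'-\sum_{k\le\kappa}p(k)\Delta_k .
\end{equation}

\section{Canonical models}\label{sec:main}

For the rest of the paper we make the following assumption.

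\begin{assumption}\label{ass}
We have $N\ge5\ell+50$, and $X$ is very general of its multidegree.
\end{assumption}

In particular $\iota>50$. Suppose that $\delta>0$. If $p$ has real roots $r_1\le r_2$, they are positive and $1/r_1+1/r_2=\iota/4$, so $r_1<1$. By \eqref{eq:t} there is therefore an integer $\kappa\ge0$ such that
\[
\mathbf t_k=0\quad\Longleftrightarrow\quad 1\le k\le\kappa .
\]
From now on $\kappa$ denotes this integer. If $\kappa\ge1$, then $\kappa\le r_2<\kappa+1$.

\begin{theorem}\label{thm:main}
Suppose that $\delta>0$ and $d\ge2\kappa+2$. Then $M_d$ is a variety of general type and $M_d^\kappa$ is its canonical model. That is, for every smooth projective variety $\widetilde M$ birational to $M_d$,
\[
\operatorname{Proj}\bigoplus_{m\ge0}H^0(\widetilde M,mK_{\widetilde M})\simeq M_d^\kappa .
\]
The divisors contracted by $\varphi:M_d\to M^\kappa_d$ are the components of those $\Delta_k$ with $\mathbf t_k=0$. The log discrepancy of such a divisor is the order of vanishing of $\mathcal I_k$ at $q=\infty$. In particular, $K_{M_d}$ is ample if and only if $\mathbf t_1\ne0$.
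\end{theorem}

The local input to the proof is the next statement, which does not require $\delta>0$.

\begin{theorem}\label{thm:sing}
Let $d\ge1$ and $n\ge0$.
\begin{enumerate}
\item $X_{0,n,d}$ is an irreducible local complete intersection of the expected dimension, flat over the stack of pointed nodal curves. It has rational singularities, and it forms a log canonical pair with its boundary divisor.
\item The maps with nontrivial automorphisms have codimension at least three in $X_{0,n,d}$, and $M_d$ has canonical singularities.
\end{enumerate}
\end{theorem}

\begin{remark}
For hypersurfaces, the irreducibility and the dimension are due to Harris, Roth and Starr \cite{HRS}. We have not optimized the constants in Assumption \ref{ass}, and our argument does not reach small index. The degrees $d\le2\kappa+1$ are not covered by Theorem \ref{thm:main}.
\end{remark}

\section{The proof of Theorem \ref{thm:sing}}\label{sec:sing}

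We abbreviate ``local complete intersection'' to lci. We use the following facts about schemes of finite type over $\CC$, near a given point.
\begin{enumerate}
\item[(a)] If a Cartier divisor has rational singularities, so does the ambient scheme. If the base and the fibre of a flat morphism have rational singularities, so does the source \cite{El}.
\item[(b)] An lci has rational singularities if and only if it has canonical singularities \cite[Corollary 5.24]{KM}.
\item[(c)] If $x_1,\dots,x_s$ is a regular sequence on $Y$ whose zero scheme is an lci with rational singularities, then $(Y,\sum\operatorname{div}x_i)$ is log canonical. This follows from (a), (b) and repeated inversion of adjunction \cite{Ka}.
\end{enumerate}

We begin with a criterion for rational singularities. Its proof combines degeneration to a cone, as in \cite{St}, with counting jets, as in \cite{GH}.

\begin{lemma}\label{lem:quadrics}
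Let $Y$ be smooth and let $\Phi:Y\to\CC^R$ vanish at $y$. Suppose that, whenever $\alpha$ is a nonzero linear form and $\alpha\circ\Phi$ is critical at $y$, the Hessian of $\alpha\circ\Phi$ at $y$ has rank greater than $2R$. Then near $y$ the scheme $\Phi^{-1}(0)$ has codimension $R$ and rational singularities.
\end{lemma}

\begin{proof}
Let $R-h$ be the rank of $d\Phi_y$. After a linear change, $h$ components of $\Phi$ are critical at $y$ and the others cut out a smooth subvariety $Y'$, of dimension $m$ say. Restriction to a subspace of codimension $R-h$ lowers the rank of a quadratic form by at most $2(R-h)$. So the critical components have quadratic parts $b_1,\dots,b_h$ on $T_yY'$ whose nontrivial combinations all have rank at least $2h+1$. We deform $Y'$ to its tangent space. By (a), it suffices to show that $Z=\{b_1=\dots=b_h=0\}\subset\mathbb A^m$ has codimension $h$ and rational singularities.

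Spread the $b_i$ out over a finitely generated ring in which $2$ is invertible, so that the rank condition holds at all geometric points. Let $\mathbb F$ be a finite field over this ring, with $u$ elements. Let $A=\mathbb F[t]/t^j$, and let $\mathbf e$ be an additive character of $A$ which is nontrivial on $t^{j-1}A$. Then
\[
\#Z(A)=u^{-hj}\sum_{\alpha\in A^h}\sum_{x\in A^m}\mathbf e(\alpha\cdot b(x)).
\]
For $1\le i\le j$ there are at most $u^{hi}$ vectors $\alpha$ divisible exactly by $t^{j-i}$. For these, the radical of $\alpha\cdot b$ has at most $u^{mj-i(2h+1)}$ elements. Squaring the inner sum shows that its modulus is at most $u^{mj-i(2h+1)/2}$. Hence
\[
\#Z(A)=u^{(m-h)j}\big(1+O(u^{-1/2})\big).
\]
The scheme of $(j-1)$-jets of $Z$ is defined by $hj$ equations in $\mathbb A^{mj}$. By the Lang--Weil estimate it is geometrically irreducible of dimension $(m-h)j$ at all closed points of the base, and so also over $\CC$. The cases $j=1,2$ show that $Z$ is a generically smooth complete intersection, hence reduced. An lci variety with irreducible jet schemes has rational singularities \cite{Mu}.
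\end{proof}

Let $S_k=H^0(\PP^1,\OO(k))$. The next estimate is what allows us to treat all degrees at once. It is obtained by varying the equations of $X$, in the spirit of \cite{Vo}.

\begin{proposition}\label{prop:rank}
Let $e\ge1$, let $g\in V\otimes S_e$ have no base points, and let $\beta_j\in S_{l_je-2}^*$ for $1\le j\le c$. Suppose that
\begin{equation}\label{eq:star}
\text{no nonzero }u\in S_{e-1}\text{ has }\beta_j(uS_{(l_j-1)e-1})=0\text{ for all }j.
\end{equation}
Then the symmetric form $b(v,w)=\sum_j\beta_j\big(d^2F_j(g)(v,w)\big)$ on $V\otimes S_{e-1}$ has rank greater than $(2\ell+12)e$.
\end{proposition}

\begin{proof}
Fix a basis of $V$. Choose linear forms $x_0,x_1$ with rational coefficients such that $g_0=x_0(g)$ and $g_1=x_1(g)$ have no common zero. Let $W=\ker x_0\cap\ker x_1$. Let $\rho$ and $\mathcal N$ be the rank and the kernel of the restriction of $b$ to $W\otimes S_{e-1}$. Let $\mathcal N^2\subset\Sym^2W\otimes S_{2e-2}$ be the span of the products of two elements of $\mathcal N$. We estimate in two ways the dimension of
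\[
\Theta=\{\tau\in\Sym^2W\otimes S_{e-1}:\ S_{e-1}\tau\subset\mathcal N^2\}.
\]

\emph{Upper bound.} For fixed $e$, $W$ and $\rho$, the triples $(F,g,\beta)$ for which the restricted form has rank $\rho$ form a locally closed subset of an affine space. Divide it into smooth strata. By generic smoothness, each stratum is smooth over a dense open subset of the space $\bigoplus\Sym^{l_j}V^*$ of equations. There are countably many strata in all, and our very general $F$ lies in all these open subsets.

So for every $G=(G_j)$ there is a vector $(G,\dot g,\dot\beta)$ tangent to the stratum through $(F,g,\beta)$. The derivative of a family of symmetric forms of constant rank vanishes on pairs of vectors in the kernel. Thus for all $\theta\in\mathcal N^2$,
\begin{equation}\label{eq:der}
\sum_j\beta_j\big(d^2G_j(g)\theta\big)+\sum_j\dot\beta_j\big(d^2F_j(g)\theta\big)+\sum_j\beta_j\big(d^3F_j(g)(\dot g\theta)\big)=0 .
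\end{equation}
Consider the linear map
\[
\Theta\longrightarrow\bigoplus_jS_{(l_j-1)e-1}\oplus(V\otimes S_{2e-1})^*
\]
which sends $\tau$ to the forms $d^2F_j(g)\tau$ and to the functional $v\mapsto\sum_j\beta_j(d^3F_j(g)(v\tau))$. We claim that it is injective.

Let $\tau$ be in its kernel, and put $\theta=u\tau$ in \eqref{eq:der}, with $u\in S_{e-1}$. The last two sums vanish. Take $G$ with a single nonzero entry $G_j=yy'x_0^ax_1^{l_j-2-a}$, where $y,y'\in V^*$. Since $x_0$ and $x_1$ vanish on $W$, we obtain
\[
\beta_j\big(\langle yy',\tau\rangle\,u\,g_0^ag_1^{l_j-2-a}\big)=0 .
\]
As $g_0,g_1$ are coprime, $g_0S_k+g_1S_k=S_{k+e}$ for $k\ge e-1$. So the products $ug_0^ag_1^{l_j-2-a}$ span $S_{(l_j-1)e-1}$. By \eqref{eq:star}, $\langle yy',\tau\rangle=0$ for all $y,y'$, and so $\tau=0$. Therefore
\begin{equation}\label{eq:upper}
\dim\Theta\le(\ell+2N)e .
\end{equation}

\emph{Lower bound.} For $0\le k\le2e-2$, the formula for $b$ defines a pairing of $W\otimes S_k$ with $W\otimes S_{2e-2-k}$. Let $\rho_k$ be its rank and $\mathcal N_k\subset W\otimes S_k$ its kernel. Multiplication by the two coordinates of $\PP^1$ gives exact sequences
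\[
0\to\mathcal N_{k-1}\to\mathcal N_k\oplus\mathcal N_k\to\mathcal N_{k+1}.
\]
Thus $\rho_k$ is a concave function of $k$. It is also symmetric about $k=e-1$, so $\rho_k\le\rho$.

Put $\sigma=N-2-2\rho/e$ and suppose that $\sigma>0$. Write $e-1=k+k'$ with $k+1\ge e/2$ and $k'+1\ge e/2$. Then
\[
\dim\mathcal N_k\ge\sigma(k+1),\qquad\dim\mathcal N_{k'}\ge\sigma(k'+1).
\]
Moreover $\mathcal N_k\mathcal N_{k'}\subset\Theta$, because $S_{e-1}=S_{k'}S_k$ and both $S_{k'}\mathcal N_k$ and $S_k\mathcal N_{k'}$ lie in $\mathcal N$.

Regard elements of $W\otimes S_k$ as vectors over the function field of $\PP^1$. A $\CC$-subspace whose span over this field has dimension $s$ has complex dimension at most $s(k+1)$. So $\mathcal N_k$ contains vectors $v_1,\dots,v_{\lceil\sigma\rceil}$ which are independent over the function field. If $v_iw\in\sum_{j<i}v_j\mathcal N_{k'}$, then $w$ is in the span of $v_1,\dots,v_{i-1}$, since the symmetric algebra of the quotient by this span is a domain. It follows that
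\[
\dim\Theta\ge\sum_{i=1}^{\lceil\sigma\rceil}(\sigma-i+1)(k'+1)\ge\frac{\sigma^2e}4 .
\]
With \eqref{eq:upper} and $\ell\le N/5$, this gives $\sigma\le2\sqrt{11N/5}\le N/5+11$. The last bound is trivial if $\sigma\le0$. Hence $2\rho/e\ge4N/5-13\ge4\ell+27$.
\end{proof}

Call a scheme \emph{good} at a point if the following holds. Any $s\le6$ functions which vanish there and have independent differentials on the Zariski tangent space form a regular sequence, and their zero scheme is an lci with rational singularities at that point. The case $s=0$ is included.

\begin{proposition}\label{prop:mor}
For $e\ge1$, evaluation at a point $o\in\PP^1$ is a flat morphism $\Mor_e(\PP^1,X)\to X$ of relative dimension $\iota e$. Its source and its fibres are good at every point.
\end{proposition}

\begin{proof}
Let $t\in S_1$ vanish at $o$. The degree $e$ maps $g:\PP^1\to\PP$ with $g(o)\in X$ form a variety $\mathcal A$ which is smooth over $X$. Locally we normalize $g\in V\otimes S_e$ by setting one coordinate of $g(o)$ equal to $1$. The fibre through $g$ is then open in $g+tV\otimes S_{e-1}$. The scheme $\Mor_e(\PP^1,X)$ is the zero scheme in $\mathcal A$ of
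\[
\Phi(g)=(F_j(g)/t)_j\in\bigoplus_jS_{l_je-1}\simeq\CC^{\ell e}.
\]

Let $\Phi(g)=0$ and $\alpha=(\alpha_j)\ne0$, and suppose that $\alpha\circ\Phi$ is critical at $g$ on the fibre. This means that $\sum\alpha_j(dF_j(g)v)=0$ for all $v\in V\otimes S_{e-1}$. The Hessian on the fibre is the form $b$ of Proposition \ref{prop:rank}, with $\beta_j=\alpha_j(t\,\cdot)$.

We check \eqref{eq:star}. If it fails for some $u$, all the $\alpha_j$ factor through restriction to the subscheme $D=\{tu=0\}$, which has length $e$. The restriction $S_{e-1}\to H^0(\OO_D)$ is surjective, and $dF(g):V\otimes\OO_D\to\OO_D^c$ is surjective since $X$ is smooth. Hence $\alpha=0$, a contradiction.

So the Hessian has rank greater than $2(\ell e+6)$. If $\alpha\circ\Phi$ is critical on $\mathcal A$, then it is critical on the fibre, and its Hessian on $\mathcal A$ has at least the same rank. Now append to $\Phi$ at most six functions with independent differentials on $\ker d\Phi$. These do not occur in any critical combination, so Lemma \ref{lem:quadrics} applies, both on $\mathcal A$ and on the fibre. Flatness follows because the fibres have the expected codimension.
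\end{proof}

Let $f:C\to X$ be a map of degree $d$ from a nodal curve of genus zero, and choose a point $o\in C$. For each component $C_i$ let $o_i$ be the point of $C_i$ nearest to $o$. Put
\[
\mathcal T_i=\begin{cases}H^0(C_i,f^*T_X(-o_i))&\text{if $o_i$ is a node,}\\ H^0(C_i,f^*T_X)&\text{if $o_i=o$ is a smooth point of $C$.}\end{cases}
\]

\begin{lemma}\label{lem:tower}
The scheme $\Mor(C,X)$ has dimension $\dim X+\iota d$ at $f$. For each noncontracted $C_i$, choose at most six functions on $\Mor(C_i,X)$ which vanish at $f|_{C_i}$ and have independent differentials on $\mathcal T_i$. Together they form a regular sequence on $\Mor(C,X)$ at $f$, and their zero scheme is an lci with rational singularities at $f$.
\end{lemma}

\begin{proof}
Start from $X$ if $o$ is a node, and otherwise from the space of maps of the component through $o$. Attach the other components one at a time, moving away from $o$. Each step is a base change of the evaluation at $o_i$, restricted to the zero scheme of the chosen functions. By Proposition \ref{prop:mor} it is flat, and its fibre is an lci of the expected dimension with rational singularities. A contracted component changes nothing. Now apply (a).
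\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}(1)]
Let $\Def(C)$ be a miniversal deformation space of the pointed source of a stable map. Let $\widetilde Y\to\Def(C)$ be the relative space of maps to $X$, a smooth chart of $X_{0,n,d}$. It is cut out by $\ell d+c$ equations in a scheme smooth over $\Def(C)$, and by Lemma \ref{lem:tower} its fibres have that codimension. So it is an lci, flat over $\Def(C)$, and its fibres have rational singularities. The boundary is the preimage of a union of coordinate hyperplanes. The statements on singularities now follow from (a) and (c).

By flatness, maps with smooth source are dense. It remains to show that $\Mor_d(\PP^1,X)$ is irreducible. It is open in the subscheme of $\PP(V\otimes S_d)$ defined by the $\ell d+c$ equations $F_j(g)=0$. The solutions with a base divisor of degree $k\ge1$ have dimension $\dim X+\iota(d-k)+k$. So this subscheme is a complete intersection, and the complement of $\Mor_d(\PP^1,X)$ in it has codimension at least $\iota-1$. By Hartshorne's connectedness theorem \cite{Ha}, $\Mor_d(\PP^1,X)$ is connected. Being normal, it is irreducible.
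\end{proof}

For the coarse space we use a version of the Reid--Tai criterion which works on singular charts.

\begin{lemma}\label{lem:age}
Let $\gamma$ be an automorphism of order $r>1$ of a stable map $(C,f)\in X_{0,0,d}$. On a $\gamma$-equivariant \'etale chart $Y$ at $(C,f)$ there is a regular sequence $x_1,\dots,x_s$ of eigenfunctions with the following properties.
\begin{enumerate}
\item The pair $(Y,\sum\operatorname{div}x_i)$ is log canonical.
\item Let $\zeta$ be any primitive $r$-th root of unity, and write $\gamma^*x_i=\zeta^{w_i}x_i$ with $0\le w_i<r$. Then $\sum w_i\ge r$, and at least three $w_i$ are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual graph of $C$ is a tree, so $\gamma$ preserves a node or a component, and hence fixes a point $o$. We use this point to define the $\mathcal T_i$. For noncontracted $C_i$, let $\mathfrak a_i\subset\mathcal T_i$ be the space of vector fields on $C_i$ which vanish at the nodes. It has dimension at most three, and $\bigoplus\mathfrak a_i$ is the Lie algebra of $\Aut C$.

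Choose spaces $U_i$ of functions on $\Mor(C_i,X)$, vanishing at $f|_{C_i}$, whose differentials map isomorphically to $\mathfrak a_i^*$. For the $C_i$ in one $\gamma$-orbit, choose also three-dimensional spaces $U_i'$ of such functions whose differentials embed in $(\mathcal T_i/\mathfrak a_i)^*$. There is room for them, since $\dim\mathcal T_i\ge\iota$. By complete reducibility these choices can be made so that $U=\bigoplus U_i$ and $U'=\bigoplus U'_i$ are $\gamma$-invariant.

Extend the functions equivariantly to $\widetilde Y$. The zero scheme $Y$ of $U$ is \'etale over $X_{0,0,d}$ at $f$, because $\bigoplus\mathfrak a_i$ is the relative tangent space of $\widetilde Y\to X_{0,0,d}$. By Lemma \ref{lem:tower}, a basis of $U'$ and the coordinates of $\Def(C)$ form a regular sequence on $Y$, and their zero scheme is an lci with rational singularities. By (c), an eigenbasis $x_1,\dots,x_s$ of $U'$ satisfies (1). It remains to choose $U'$ so that (2) holds.

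Suppose first that some noncontracted component has an orbit of size $k\ge2$, and use this orbit. Then $U'$ is a sum of three representations induced from characters of $\langle\gamma^k\rangle$. The exponents of each one are $w+jr/k$ for $0\le j<k$, with $0\le w<r/k$. Their sum is at least $r/2$, and (2) follows.

Otherwise $\gamma$ preserves all noncontracted components. By stability it acts on one of them with order $a\ge2$. On this component $f(z)=f'(z^a)$, where $z$ is a coordinate vanishing at $o_i$. The direct image of $\OO(-o_i)$ under $z\mapsto z^a$ is a sum of copies of $\OO(-1)$, one for each character of $\mathbb Z/a$. So each character occurs in $\mathcal T_i$ at least $\chi(f'^*T_X(-1))\ge\iota$ times. We take $U'$ with characters $\xi,\xi^{-1},\xi$, where $\xi\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}(2)]
The fixed locus of $\gamma$ lies in the zero locus of the $x_i$ with $w_i\ne0$, so it has codimension at least three. The statement for $n>0$ follows since $X_{0,n,d}\to X_{0,0,d}$ is flat and representable.

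\'Etale locally, $M_d$ is a quotient of a chart $Y$ by a finite group which acts freely in codimension one. Extend a divisorial valuation of the quotient to a valuation $v$ of $Y$, normalized to have value group $\mathbb Z$. Its inertia group is cyclic, of some order $r$. The log discrepancy downstairs is $A_Y(v)/r$, where $A_Y(v)$ is the log discrepancy on $Y$. If $r=1$, this is at least $1$ by (b).

If $r>1$, a generator $\gamma$ of the inertia group fixes the centre of $v$ pointwise. We apply Lemma \ref{lem:age} at a closed point of the centre. The element $\gamma$ acts trivially on the residue field of $v$, and by a primitive root $\zeta$ on $\mathfrak m_v/\mathfrak m_v^2$. Hence $v(x_i)\equiv w_i$ modulo $r$, and so $v(x_i)\ge w_i$. The lemma gives
\[
A_Y(v)\ge\sum v(x_i)\ge\sum w_i\ge r .\qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

We first prove two lemmas on a family $\mathcal C\to B$ of quasimaps over a smooth projective curve. The first is a semipositivity statement of a familiar kind; see \cite{FS} for weighted curves and \cite{Hat} for positivity on quasimap spaces. In that lemma we allow marked sections disjoint from the base points, and $\omega$ then includes these sections.

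We may make finite base changes. After doing so, the normalization of $\mathcal C$ is a disjoint union of families with smooth general fibre. We call their minimal resolutions $S\to B$ the \emph{surfaces of the family}. The fibres of $S$ are reduced, and $\omega$ pulls back to $\omega_{S/B}$ plus the sections given by the nodes and the markings.

If $\sigma\ne\sigma'$ are sections of $S$, then
\begin{equation}\label{eq:vert}
\omega_{S/B}+\sigma+\sigma'\ \text{ is linearly equivalent to an effective vertical divisor.}
\end{equation}
Indeed, $\omega_{S/B}(\sigma')$ has no cohomology on the fibres. So restriction to $\sigma$ identifies the direct image of $\omega_{S/B}(\sigma+\sigma')$ with $\OO_B(\sigma^*\sigma')$, which has a nonzero section. The corresponding divisor on $S$ has degree zero on the fibres, so it is vertical.

\begin{lemma}\label{lem:nef}
Let $\epsilon>0$ be real. Suppose that all base points have length at most $1/\epsilon$, and that $\omega+\epsilon H$ has nonnegative degree on every component of every fibre. Then $\omega+\epsilon H$ is nef.
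\end{lemma}

\begin{proof}
It suffices to intersect with a section $\sigma_0$ of a surface $S$ of the family. Choose $m\ge\epsilon$ general linear forms on $V$, and represent $\epsilon H$ by $\epsilon/m$ times the sum of their divisors. On the generic fibre, each form vanishes at a base point to order equal to its length. The other zeros of the forms are simple, mutually distinct, and distinct from the nodes and the markings. After a base change we thus have
\[
\omega+\epsilon H\equiv\omega_{S/B}+\sum_{i\ge0}a_i\sigma_i+(\text{effective vertical}),
\]
where the $\sigma_i$ are distinct sections, $0\le a_i\le1$ and $\sum a_i\ge2$.

Choose $0\le b_i\le a_i$ with $b_0=a_0$ and $\sum b_i=2$. The vertices of the polytope $\{0\le b_i\le1,\ \sum b_i=2\}$ have two entries $1$ and all others $0$. So $\sum b_i\sigma_i$ is a convex combination of divisors $\sigma_j+\sigma_k$ with $j\ne k$. By \eqref{eq:vert},
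\[
\omega+\epsilon H\equiv\sum_{i\ne0}(a_i-b_i)\sigma_i+(\text{effective vertical}),
\]
and this has nonnegative intersection with $\sigma_0$.
\end{proof}

In particular, $H$ and $\omega+H$ are nef on every family of unpointed stable maps of degree $d\ge2$.

\begin{lemma}\label{lem:const}
Let $S$ be a surface of such a family, and suppose that $(\omega+2H)^2=0$ on $S$. Then the general fibres of $S$, together with their nodal sections and their maps to $\PP$, are isomorphic to each other.
\end{lemma}

\begin{proof}
All products of the nef classes $H$ and $\omega+H$ vanish on $S$. So the nef class $\omega+3H$ is not big. The nodes and two general hyperplanes give distinct sections $\sigma_1,\dots,\sigma_m$, and $m\ge3$ by stability and because $d\ge2$. By \eqref{eq:vert}, for $j\ne k$ there is a section $s_{jk}$ of $\omega+2H$ whose horizontal divisor is $\sum_{i\ne j,k}\sigma_i$. On a general fibre the $s_{jk}$ span the complete linear system of degree $m-2$.

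The $s_{jk}$ and the given map define a rational map from $S$ to a product of two projective spaces. It is given by sections of $\omega+3H$, so its image is a curve $Z$. It embeds each general fibre, and thus identifies it with $Z$ compatibly with the maps to $\PP$. Finally, $\sigma_i$ maps into the finite subset $\{s_{jk}=0\}$ of $Z$ for $j,k\ne i$, so its image is a point.
\end{proof}

Assume now that $\delta>0$ and $d\ge2\kappa+2$.

\begin{proposition}\label{prop:strict}
The class $K'$ has positive degree on every complete curve in the coarse space of $\PP_d^\kappa$.
\end{proposition}

\begin{proof}
Take a family of stable maps over $B$. We must show that $\varphi^*K'\cdot B\ge0$, with equality only if $\varphi$ contracts $B$.

Suppose first that $\kappa=0$. We rewrite \eqref{eq:K} as
\[
K=\pi_*\Big(2(\omega+H)^2+\big(\tfrac\iota2-4\big)H(\omega+H)+p(1)H^2\Big).
\]
The three coefficients are positive, and $H$ and $\omega+H$ are nef. So $K\cdot B\ge0$. In the case of equality, Lemma \ref{lem:const} applies to every surface of the family, and $B$ maps to a point.

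Suppose now that $\kappa\ge1$, and put $\Lambda=H'+r_2\omega'$. This is the pull-back of $H+r_2\omega$ from the family of quasimaps. There the base points have length at most $\kappa\le r_2$. The class has positive degree on every component of a fibre: tails have degree at least $\kappa+1>r_2$, an irreducible fibre has degree $d>2r_2$, and the other components are covered by stability. By Lemma \ref{lem:nef} with $\epsilon=1/r_2$, the class $\Lambda$ is nef.

Since $r_1+r_2=\iota/\delta$ and $r_1r_2=4/\delta$, the quadratic form in \eqref{eq:K} factors:
\[
\varphi^*K'=\frac\delta2\,\pi_*\big((H'+r_1\omega')\Lambda\big).
\]
The class $\Lambda$ has degree zero on the contracted tails, so $\pi_*(T_k\Lambda)=0$ for $k\le\kappa$. We may therefore replace $H',\omega'$ by $H,\omega$ in the first factor, which gives
\begin{equation}\label{eq:factor}
\varphi^*K'=\frac\delta2\,\pi_*\Big(\big((1-r_1)H+r_1(\omega+H)\big)\Lambda\Big).
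\end{equation}
As $0<r_1<1$, this has nonnegative degree on $B$.

Suppose that the degree is zero. Then $H\Lambda=(\omega+H)\Lambda=0$ on every surface $S$ of the family. Let $S$ correspond to a component which survives in the general quasimap. Then $\Lambda$ is nef and has positive degree on the fibres of $S$. By the Hodge index theorem the nef class $\omega+2H$, being orthogonal to $\Lambda$, has square zero. By Lemma \ref{lem:const}, all surviving components are constant, together with their maps and the points where other components are attached. The degrees of the contracted tails are generically constant too. So $\varphi$ contracts $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On a fixed curve $C$, the quasimaps to $X$ with a base divisor of degree $k$ have dimension at most $\dim X+\iota(d-k)+k$, by Lemma \ref{lem:tower}. So the locus in $X^\kappa_d$ of quasimaps with base points has dimension at least $\iota-1$ below the expected one. Its complement is an open substack of $X_{0,0,d}$. Hence $X^\kappa_d$ is an irreducible normal lci of the expected dimension, with canonical class $K'$, and $\varphi:X_{0,0,d}\to X_d^\kappa$ is birational.

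The exceptional divisors of $\varphi$ are the components of $\Delta_1,\dots,\Delta_\kappa$, and these divisors are reduced by Theorem \ref{thm:sing}. A nonzero exceptional divisor is not $\mathbb Q$-linearly trivial. So by \eqref{eq:disc} the relative canonical divisor of $\varphi$ is
\begin{equation}\label{eq:rel}
\sum_{k\le\kappa}(-p(k))\Delta_k\ \ge0 .
\end{equation}
The log discrepancies are $1-p(k)$, the orders of vanishing of the $\mathcal I_k$ at infinity.

By Theorem \ref{thm:sing}, both stacks agree with their coarse spaces outside codimension three, and $M_d$ has canonical singularities. Together with \eqref{eq:rel} this gives
\begin{equation}\label{eq:rings}
H^0(\widetilde M,mK_{\widetilde M})=H^0(M_d,mK)=H^0(M^\kappa_d,mK').
\end{equation}

Next we check, as in \cite{St}, that $K$ is big. By \eqref{eq:K} and \eqref{eq:Hw},
\[
K=\frac{\delta d-\iota}{2d}\,\HH+\sum_k\Big(\frac{\iota k(d-k)}{2d}-2\Big)\Delta_k .
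\]
The boundary coefficients are positive since $\iota>8$. From $p(\kappa+1)>0$ we get $\delta(\kappa+1)>\iota-4$, so $\delta d>2\iota-8>\iota$. The class $\HH$ is the pull-back of an ample class from the Chow variety. For $a\ge2$, the $a$-fold covers have codimension $\iota(d-d/a)-2(a-1)>0$. So the map to the Chow variety is generically finite, and $\HH$ and $K$ are big. The argument for $\HH$ is valid for all $d\ge1$ and all $\delta$.

Thus $M_d$ is of general type, and its canonical ring is finitely generated \cite{BCHM}. By \eqref{eq:rings} and Proposition \ref{prop:strict}, $\varphi^*K'$ is nef and big and has a finitely generated section ring. So it is semiample \cite[Theorem 2.3.15]{La}, and then so is $K'$. By Proposition \ref{prop:strict}, the morphism defined by a multiple of $K'$ is finite. Hence $K'$ is ample on $M_d^\kappa$, and \eqref{eq:rings} completes the proof.
\end{proof}

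\section{Applications}\label{sec:app}

Since the canonical model is a moduli space, one can recover $X$ from its singularities.

\begin{theorem}\label{thm:torelli}
Let $(X,d)$ and $(X',d')$ satisfy the hypotheses of Theorem \ref{thm:main}, with $d,d'\ge3$. The dimensions and multidegrees of $X$ and $X'$ may differ. If the space of degree $d$ rational curves on $X$ is birational to the space of degree $d'$ rational curves on $X'$, then $X\simeq X'$ and $d=d'$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} it suffices to reconstruct $X$ from the variety $M^\kappa_d$. The dimension $\dim X+\iota d-3$ of this variety then gives $d$.

The strict henselization of $M_d^\kappa$ at a point $z$ is $Y/\Aut z$, where $Y$ is a normal lci and the action is free outside codimension three. By purity for complete intersections \cite[X.3.3, X.3.4]{SGA}, $Y$ dominates every connected normal finite cover of $Y/\Aut z$ which is \'etale outside codimension three. So the order $|\Aut z|$ depends only on the variety $M_d^\kappa$. The same is then true of the function
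\[
\mu(z)=\dim_z\{z':|\Aut z'|\ge|\Aut z|\},
\]
and of the closure $Z$ of the set on which $\mu$ attains its minimum. Note that $\mu(z)$ is the dimension of the space of $\Aut z$-equivariant deformations of $z$.

The map $C\to X$ underlying $z$ factors through a map $\bar f$ from the genus zero nodal curve $\bar C=C/\Aut z$. Let $e$ be the degree of $\bar f$. Varying $\bar f$ with $C$ and the base divisor fixed gives equivariant deformations, parametrized by a scheme of dimension $\dim X+\iota e$. An isomorphism class in this family has dimension at most three for each noncontracted component of $\bar C$. Hence
\begin{equation}\label{eq:mu}
\mu(z)\ge\dim X+(\iota-3)e .
\end{equation}

\emph{The case $\kappa\ge1$.} Let $s,t$ be coordinates on $\PP^1$. For $x\in X$, the quasimap $x\otimes(s^d-t^d)$ is invariant under the dihedral group of order $2d$. Its equivariant deformations lie in $V\otimes(s^d-t^d)$, so $\mu=\dim X$ at this point. By \eqref{eq:mu} this is the minimum, and it is attained only when $e=0$.

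A quasimap with $e=0$ is a pair consisting of a point of $X$ and a curve $w$ with a base divisor, and its automorphisms are those of $w$. If $\mu=\dim X$, then $w$ is isolated among the curves with at least as many automorphisms. There are finitely many such $w$, and for each of them the condition $\mu=\dim X$ is open in $X$. So every component of $Z$ is the image of an injective morphism from $X$, and its normalization is $X$.

\emph{The case $\kappa=0$.} Here $e\ge1$. We claim that the minimum of $\mu$ is $\dim X_{0,1,1}=\dim X+\iota-2$. If $e\ge2$, then $\mu$ is larger than this by \eqref{eq:mu}. If $e=1$, then $z$ covers a line, and varying $\bar f$ gives $\mu(z)\ge\dim X+\iota-\dim G$. Here $G$ is the group of automorphisms of the line which preserve the isomorphism class of $z$.

The group $G$ preserves the finite set of branch points and images of nodes, which is nonempty. So $\dim G\le2$, with equality only if this set is a single point. In that case $z$ consists of $d$ copies of a pointed line, attached to a contracted stable curve $w$ with $d$ unordered marked points.

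Take $w=\PP^1$, marked at the $d$-th roots of unity. Each node is fixed by a reflection, which acts by $-1$ on its smoothing parameter. The configuration $w$ is equivariantly rigid. So equivariant deformations only move the pointed line, and the claim follows. As in the first case, every component of $Z$ has normalization $X_{0,1,1}$.

The variety $X_{0,0,1}$ of lines is smooth of Picard number one \cite{DM}. So $X_{0,1,1}$ has Picard number two, and its two extremal contractions map onto $X_{0,0,1}$ and onto $X$, the latter having smaller dimension. Since $X$ has Picard number one, the normalization of a component of $Z$ tells us which case we are in, and in both cases it determines $X$.
\end{proof}

We now return to quantum K-theory. On $\PP_{0,0,d}$ consider the tautological line bundle
\[
\mathcal P=K_{\PP_{0,0,d}}\otimes\det E_{0,d}\otimes\OO\Big(\sum_{k\le\kappa}p(k)\Delta_k\Big).
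\]

\begin{theorem}\label{thm:pluri}
Under the hypotheses of Theorem \ref{thm:main}, for all $m\ge2$,
\[
h^0(\widetilde M,mK_{\widetilde M})=\chi\big(\PP_{0,0,d},\,e_K(E_{0,d})\otimes\mathcal P^m\big).
\]
\end{theorem}

\begin{proof}
The variety $M_d^\kappa$ has canonical singularities and $K'$ is ample. By \eqref{eq:rings} and Kawamata--Viehweg vanishing, the left side is $\chi(X^\kappa_d,mK')$. The charts of $X^\kappa_d$ are \'etale over $M^\kappa_d$ in codimension one, so they have rational singularities. So does $X_{0,0,d}$, and hence $R\varphi_*\OO=\OO$. By \eqref{eq:rel}, $\mathcal P$ restricts to $\varphi^*K'$. Finally, the Koszul complex of $E_{0,d}$ resolves the structure sheaf of $X_{0,0,d}$.
\end{proof}

The right side is an Euler characteristic on a smooth stack with a torus action, and can be evaluated by localization. We make no claim for $m=1$.

The last theorem needs only Assumption \ref{ass}. Let $h=1-P$, let $i:X\to\PP$ be the inclusion, and let $\star$ be the small quantum K-product of $X$. Write
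\[
i_*(h^a\star h^b)=\sum_{d\ge0}\sum_{m=0}^{N-1}N_{a,b}^{m,d}\,Q^dh^m .
\]

\begin{theorem}\label{thm:K}
Let $d\ge1$.
\begin{enumerate}
\item Let $Y\subset X_{0,n,d}$ be the locus where, for each $j$, the $j$-th marked point maps to a general linear subspace of codimension $a_j$. If $\widehat Y$ is a resolution of its coarse space, then
\[
\langle h^{a_1},\dots,h^{a_n}\rangle_{0,n,d}=\chi(\widehat Y,\OO_{\widehat Y}).
\]
\item Let $Y_x$ be a general fibre of $ev:X_{0,1,d}\to X$. The rank of the degree $d$ term $ev_*\big(\OO^{vir}/(1-qL)\big)$ of the $J$-function has the following expansion at $q=\infty$:
\[
(-1)^{\iota d+1}\sum_{k\ge1}q^{-k}\,h^0(Y_x,K_{Y_x}\otimes L^k).
\]
\item $(-1)^{m+\iota d-a-b-c}\,N_{a,b}^{m,d}\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:sing}, $\OO^{vir}=\OO$. By Bertini's theorem and generic smoothness, $Y$ and $Y_x$ are lci of the expected dimension with canonical singularities, and they form log canonical pairs with their boundaries. They are schemes outside codimension three, and each of their components meets any dense open substack fixed in advance. Their coarse spaces have rational singularities, which proves (1).

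Let $H_n$ be the hyperplane class at the last marked point. The stack $X_{0,n,d}$ is the universal curve over $X_{0,n-1,d}$. So $A_n=\psi_n+2H_n$ is nef by Lemma \ref{lem:nef}. By \eqref{eq:psi}, $A_1-\HH/d^2$ is $\mathbb Q$-linearly equivalent to an effective divisor. The same holds for $A_n-\HH/d^2$, since $\psi_n$ exceeds its pull-back from $X_{0,1,d}$ by boundary divisors. Recall also that $\HH$ is big on $M_d$.

On $Y_x$ we have $A_1=\psi_1$. Each component of $Y_x$ maps generically finitely to the Chow variety, so $\HH$ is big on it. Hence $L$ is nef and big on each component. Since $\dim Y_x=\iota d-2$, Kawamata--Viehweg vanishing and Serre duality give
\[
\chi(Y_x,L^{-k})=(-1)^{\iota d}h^0(Y_x,K_{Y_x}\otimes L^k),\qquad k\ge1 .
\]
At $q=\infty$ we have $1/(1-qL)=-\sum_{k\ge1}q^{-k}L^{-k}$, and (2) follows.

For (3) we use the vanishing argument that \cite{BCMP} give for flag varieties. Let $D\subset X_{0,3,d}$ be the boundary divisor where the third marked point is separated from the first two, so that $D\sim\psi_3$. The inclusion--exclusion formula for the inverse of the quantum metric (\cite{G00,Lee}; see \cite[Remark 5.3]{BM}) says that the coefficient of $Q^d$ in $h^a\star h^b$ is
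\[
ev_{3*}\big(ev_1^*h^a\otimes ev_2^*h^b\otimes\OO(-D)\big).
\]
The basis of $K^0(\PP)$ dual to the $h^m$ consists of the classes $Ph^{N-1-m}$. Hence
\[
N_{a,b}^{m,d}=\chi\big(Y,\OO(-D-H_3)\big),
\]
where $Y$ is as in (1) with codimensions $(a,b,N-1-m)$. If $Y$ is nonempty, its dimension is $m+\iota d-a-b-c$.

A general fibre of $X_{0,3,d}\to X_{0,0,d}$ is the blow-up of $(\PP^1)^3$ along the small diagonal. On it, $2A_3$ is an effective class plus the pull-back of the ample divisor $\{z_1=z_3\}+\{z_2=z_3\}$. So $A_3+t\HH$ is big for $t\gg0$. Adding the effective class $td^2A_3-t\HH$, we see that $A_3$ is big. It is then big on each component of $Y$. Now
\[
D+H_3\equiv\tfrac12D+\tfrac12A_3,
\]
and $(Y,\frac12D)$ is Kawamata log terminal. By \cite[Theorem 2.70]{KM}, applied on the coarse space, $\OO(-D-H_3)$ has cohomology only in degree $\dim Y$.
\end{proof}

We end with an example. Let $X$ be a very general hypersurface of degree $16$ in $\PP^{N-1}$. Theorem \ref{thm:main} applies for $130\le N\le255$, and
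\[
p(1)=138-N,\qquad p(2)=530-3N,\qquad p(3)=1178-6N .
\]
For $N\le137$ the mirror map starts in degree one, and the Kontsevich space has ample canonical class for every $d\ge2$. For $138\le N\le176$ it starts in degree two, and for $d\ge4$ the canonical model is obtained by turning the tails of degree one into base points. At $N=138$ this contraction is crepant, so the canonical class of the Kontsevich space is nef but not ample. For $177\le N\le196$ and $d\ge6$, the tails of degree two are contracted as well. At $N=255$ one has $\kappa=238$.

\end{document}
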